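\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.3cm]{geometry}
\title{The lattice isomorphism problem in single exponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\Can}{Can}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Min}{Min}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\begin{document}
\maketitle

\begin{abstract}
Two lattices of rank $n$, with rational Gram matrices $Q$ and $Q'$, are {\em isometric} if
\begin{equation*}
Q'=B^{T}QB\mbox{~for some~}B\in GL_n(\Z).
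\end{equation*}
Deciding this is the {\em lattice isomorphism problem}, which Haviv and Regev solved in time $n^{O(n)}$. We show that it can be solved deterministically in time $2^{O(n)}$, up to a factor polynomial in the size of the input. Within the same bound we compute a canonical Gram matrix and generators of the automorphism group. The main step uses a variant of Delaunay's empty spheres to attach to every lattice an invariant family of $2^{O(n)}$ subspaces of dimension between $n/3$ and $2n/3$.
\end{abstract}

\section{Introduction}
A lattice $L$ of rank $n$ is given by the {\em Gram matrix} $Q$ of one of its bases. We suppose that $Q$ is rational and denote by $\ell$ the largest bit length of its entries. Two Gram matrices describe isometric lattices exactly when
\begin{equation}\label{equivalence}
Q'=B^{T}QB\mbox{~for some~}B\in GL_n(\Z).
\end{equation}
The {\em lattice isomorphism problem} is to decide (\ref{equivalence}) and to find $B$. A {\em canonical form} is a rule which assigns to every lattice one of its Gram matrices, $\Can(L)$, in such a way that isometric lattices get the same matrix. We call a running time {\em single exponential} if it is at most $2^{O(n)}\ell^{O(1)}$.

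The problem occurs in classifications of lattices and of Delaunay polytopes, and its hardness is used in cryptography (see \cite{DvW} and \cite{BGPS}). It is at least as hard as graph isomorphism, see \cite{DSV}. In practice it is solved by the backtrack search of Plesken and Souvignier \cite{PS}. Haviv and Regev \cite{HR} proved the bound $n^{O(n)}\ell^{O(1)}$. Their algorithm lists all isometries, and for that task the bound has the right order, since $\Z^n$ has $2^nn!$ automorphisms. A canonical form was obtained in \cite{DHVW} from the canonical labeling of a graph which may have exponentially many vertices.

Shortest and closest vectors can be found in single exponential time, see \cite{MV}. For isomorphism such a bound was known in special cases, for example when one of the lattices is $\Z^n$ (see \cite{BGPS}). To our knowledge the general case was open, and no bound $2^{o(n\log n)}\ell^{O(1)}$ was known.

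Our plan has a parallel in the determination of the extreme Delaunay polytopes of dimension at most six by Dutour and Deza \cite{DD}. They handle lattice points on an empty sphere only through their squared distances. They also cut a computation which is too large along a family that is invariant under the symmetry group, and treat each piece with the help of its stabilizer. Their family consists of facets of the cut cone. Ours consists of subspaces, and it is found from squared distances, by means of spheres which are empty apart from a set of low rank.

In section \ref{balanced} we construct this family. In section \ref{gluing} we put in normal form the gluing between the parts of a lattice along and across a subspace. The recursion on cosets used there is adapted from the methods of Babai and Luks \cite{BL} and Luks \cite{Lu} for permutation groups (see also \cite{BCGQ} for linear codes); the subspaces of section \ref{balanced} replace the halves of a set. In section \ref{canonical} we deduce the main result, Theorem \ref{main}: {\em a canonical form, the automorphism group and the answer to the isomorphism problem can all be computed deterministically in single exponential time.}

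\section{Lattices, distances and spheres}\label{background}
\noindent General references for Delaunay polytopes are \cite{DL} and \cite{CS}. Logarithms are in base $2$.

By a {\em subspace} of a lattice $L$ we always mean a subspace of $L\otimes\R$ spanned by vectors of $L\otimes\Q$. For a subspace $W$, let $\pi_W$ be the orthogonal projection onto $W^\perp$. Then $L\cap W$ and $\pi_W(L)$ are lattices of full rank in $W$ and $W^\perp$, and their scalar products are again rational.

A non-zero vector $v\in L$ is {\em relevant} if $[0,v]$ is an edge of a Delaunay polytope of $L$. By a theorem of Voronoi (see \cite{Vo}, \cite{CS}), this holds if and only if $\pm v$ are the only shortest vectors of $v+2L$. The set $\Rel(L)$ of relevant vectors generates $L$ and has at most $2(2^n-1)$ elements. Micciancio and Voulgaris \cite{MV} compute it deterministically in single exponential time.

Let $y_1,\dots,y_j$ and $x$ be points of a Euclidean space, and let $b_1+\dots+b_j=1$. Expanding the squares gives
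\begin{equation}\label{identity}
\Big\Vert x-\sum_i b_iy_i\Big\Vert^2=\sum_i b_i\Vert x-y_i\Vert^2-\sum_{i<l}b_ib_l\Vert y_i-y_l\Vert^2 .
\end{equation}
For integral $b_i$ and $x$ the center of an empty sphere through the $y_i$, this is the formula which links hypermetrics and Delaunay polytopes in \cite{As} and \cite{DD}. We will use it with $b_i=1/j$, to show that certain points lie on a small sphere.

We also need to know that such a sphere holds few well separated points. The following estimate is an instance of the polynomial method of \cite{DGS}, combined with the inequality of Welch \cite{We}. Let $v_1,\dots,v_\nu$ be unit vectors of $\R^n$ with $\langle v_i,v_l\rangle\leq\alpha$ for $i\neq l$, where $0<\alpha\leq 1/2$. Suppose that an integer $k\geq1$ and a real $q>0$ satisfy
\begin{equation}\label{kq}
\binom{n+k-1}{k}\leq q^k\mbox{~~and~~}2\alpha^2q\leq 1 .
\end{equation}
Put $\mu_s=\nu^{-2}\sum_{i,l}\langle v_i,v_l\rangle^s$. This is the squared norm of $\nu^{-1}\sum_i v_i^{\otimes s}$, so $\mu_s\geq0$. The matrix $(\langle v_i,v_l\rangle^k)$ is positive semidefinite, of trace $\nu$ and of rank at most $q^k$. Hence $\mu_{2k}\geq q^{-k}$, and H\"older's inequality gives $\mu_{2k-2}\leq\mu_{2k}^{1-1/k}\leq q\mu_{2k}$.

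Put $\gamma=1/\max(1,\alpha q)$, so that $2\alpha\leq\gamma\leq1$ and $\alpha\gamma q\leq 1$, and consider
\begin{equation*}
f(t)=t^{2k-2}(t-\alpha)(t+\gamma)^2=t^{2k+1}+(2\gamma-\alpha)t^{2k}+\gamma(\gamma-2\alpha)t^{2k-1}-\alpha\gamma^2t^{2k-2}.
\end{equation*}
The mean of $f(\langle v_i,v_l\rangle)$ over all pairs $(i,l)$ is at least $(2\gamma-\alpha-\alpha\gamma^2q)\mu_{2k}\geq\gamma q^{-k}/2$. It is at most $f(1)/\nu\leq4/\nu$, because $f(t)\leq0$ for $t\leq\alpha$. Therefore
\begin{equation}\label{code}
\nu\leq 8q^k\max(1,\alpha q).
\end{equation}

We apply this with $\alpha=1/j$, where $j$ depends on a parameter $h$ with $2^{11}\leq h\leq 2n$:
\begin{equation*}
j=j(h)=\lceil n/h^2\rceil\mbox{~~if~~}h^6\leq n,\qquad j=j(h)=\lceil 64(n/h)^{2/3}\rceil\mbox{~~if~~}h^6>n .
\end{equation*}
In the first case (\ref{kq}) holds for $k=1$ and $q=n$, and (\ref{code}) gives $\nu\leq 8nh^2\leq n2^{h/4}$.

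In the second case $40\leq j\leq 65h^4$. Take $q=j^2/2$ and $k=\lceil 12n/j^2\rceil$. Then (\ref{kq}) holds, since $e(1+n/k)\leq e(1+j^2/12)\leq q$. So $\nu\leq 4jq^k\leq j^{2k+2}$. Using $\log j\leq\sqrt j$, we find
\begin{equation*}
\log\nu\leq 24nj^{-3/2}+4\log j\leq \frac{h}{16}+28+16\log h\leq\frac h4 .
\end{equation*}
Together with the definition of $j$, this proves:
\begin{proposition}\label{packing}
Let $2^{11}\leq h\leq2n$ and $j=j(h)$. A set of unit vectors of $\R^n$ whose pairwise scalar products are at most $1/j$ has at most $n2^{h/4}$ elements. Moreover, $hj\leq n/h+64n^{2/3}h^{1/3}+h$.
\end{proposition}

Finite subgroups $G$ of $GL_n(\Z)$ will be given by generators, and a coset $\sigma G$ by $\sigma$ and generators of $G$. By a lemma of Minkowski \cite{Mi}, reduction modulo $3$ is injective on $G$. This has two consequences.
\begin{enumerate}
\item[(G1)] Every $g\in G$ has order at most $3^n$, since its powers modulo $3$ lie in an $\F_3$-algebra of dimension at most $n$.
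\item[(G2)] $G$ is a permutation group on $3^n$ points, of order at most $3^{n^2}$. Membership in a permutation group can be tested in polynomial time (see \cite{Se}). So a list of $2^{O(n)}$ generators can be pruned to at most $2n^2$ generators in single exponential time. In the same time we can list an orbit of size $2^{O(n)}$, with coset representatives and Schreier generators for the stabilizer.
\end{enumerate}

Finally, we bound the size of the numbers once and for all. We will form spans, intersections, projections, duals, bases of sublattices and relevant vectors. By Cramer's rule and the usual bounds for Hermite normal forms, each of these operations multiplies bit lengths by at most $n^{O(1)}$. Every vector and every Gram matrix below comes from the input through a chain of $(\log n)^{O(1)}$ such operations. Long products in groups do no harm, since an isometry between two Gram matrices of bit length $\ell'$ has bit length $n^{O(1)}\ell'$. Thus all numbers have $2^{o(n)}\ell$ bits, and it is enough to count operations.

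\section{Computing balanced subspaces of a lattice}\label{balanced}
\noindent Let $L$ have rank $n\geq2$. Call a subspace {\em small} if its dimension is less than $n/3$, {\em large} if its dimension is more than $2n/3$, and {\em balanced} otherwise. We want a non-empty family $\cF(L)$ of $2^{O(n)}$ balanced subspaces, defined without reference to a basis. For $n\leq3$ the lines through the relevant vectors will do. So let $n\geq4$.

When a small subspace $W$ is fixed, we call a set $X$ of vectors small, large or balanced {\em over $W$} if the subspace $W+\spn X$ is so. Two remarks will be used repeatedly:
\begin{enumerate}
\item[(S1)] The sum of two small subspaces is not large.
\item[(S2)] A single vector is not large over $W$.
\end{enumerate}

We describe a branching procedure. It follows all alternatives at every choice, and every branch ends by {\em reporting} one or more balanced subspaces. To report a set $X$ which is balanced over $W$ means to report $W+\spn X$. The family $\cF(L)$ consists of all reported subspaces.

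A {\em state of level $h$} is a pair $(W,\cU)$, where $W$ is a small subspace and $\cU$ is a set of at most $n2^h$ small subspaces which contain $W$ and have a large sum. Levels are powers of two. We start with $W=0$ and with the lines through the relevant vectors. This is a state whose level is the least power of two $h\geq\max(n,2^{10})$.

At level $2^{10}$ we report all balanced sums of at most $n$ members of $\cU$. There is such a sum: add members one at a time, always increasing the dimension, and use (S1). It remains to pass from a level $h$ with $2^{11}\leq h\leq 2n$ to the level $h/2$.

The passage uses twice an operation which we call {\em absorption}. Its input is a small subspace $W$ and a set $\mathcal V$ of at most $n2^{2h}$ small subspaces containing $W$. For $\cB\subset\mathcal V$ put $W_\cB=W+\sum_{U\in\cB}U$, and call $\cB$ {\em efficient} if
\begin{equation}\label{efficient}
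\dim W_\cB-\dim W\geq \frac h4\,|\cB| .
\end{equation}
If $W_\cB$ is balanced for some efficient $\cB$, we report all such subspaces and end the branch. Otherwise we branch over all efficient $\cB$ such that $W_\cB$ is small and
\begin{equation}\label{saturated}
\dim\pi_{W_\cB}(U)<h/4\mbox{~~for all~~}U\in\mathcal V .
\end{equation}
The result of the absorption is $W_\cB$. To see that such a $\cB$ exists, start from the empty set and, as long as some $U$ violates (\ref{saturated}), add it to $\cB$. The set stays efficient. The subspace $W_\cB$ stays small, since it is not large by (S1) and not balanced by assumption.

Let now $(W,\cU)$ be a state of level $h\geq 2^{11}$, and put $j=j(h)$. A {\em round} has five steps.
\begin{enumerate}
\item Apply absorption to $W$ and $\cU$. Call the result $W_1$.

\item Let $A$ be the union of the sets $\Rel(\pi_{W_1}(L)\cap\pi_{W_1}(U))$ for $U\in\cU$. Each of them spans $\pi_{W_1}(U)$ and, by (\ref{saturated}), has at most $2^{h/4}$ elements. So $A$ is large over $W_1$ and $|A|\leq n2^{2h}$.

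\item In this step the words small, large and balanced are meant over $W_1$. Let $Z\subset A$ be large. For $y\in Z$ and $r\geq0$ consider the {\em ball} and the {\em sphere}
\begin{equation*}
B_Z(y,r)=\{x\in Z:\Vert x-y\Vert\leq r\},\qquad S_Z(y,r)=\{x\in Z:\Vert x-y\Vert=r\}.
\end{equation*}
If some of these finitely many sets are balanced, we report all those and {\em drop} $Z$.

Otherwise, let $r(Z)$ be the least radius of a large ball. It is positive by (S2). Every {\em open ball}
\begin{equation*}
C_Z(y)=\{x\in Z:\Vert x-y\Vert<r(Z)\},\qquad y\in Z,
\end{equation*}
is a ball of smaller radius, and so it is small. In this sense the spheres of radius $r(Z)$ are empty apart from a set of low rank. The {\em children} of $Z$ are the spheres $S_Z(y,r(Z))$ for which $B_Z(y,r(Z))$ is large. A child is not small, by (S1), and so it is large.

Put $\cA_0=\{A\}$. For $1\leq i\leq j$, let $\cA_i$ be the set, without repetitions, of all children of those members of $\cA_{i-1}$ which are not dropped. Branch over the members $Z$ of $\cA_j$ which are not dropped.

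\item Apply absorption to $W_1$ and the small subspaces $W_1+\spn C_Z(y)$, $y\in Z$. Call the result $W_2$, and put $X=\pi_{W_2}(Z)$. The set $X$ is large over $W_2$.

\item In this step the three words are meant over $W_2$. For a large $Y\subset X$, let $\Lambda(Y)$ be the lattice generated by the differences of elements of $Y$. Divide $Y$ into {\em classes}, two elements being in the same class if their difference lies in $2\Lambda(Y)$. By (S2) we have $\Lambda(Y)\neq0$, so there are at least two classes.

Begin with $Y=X$. If some classes of $Y$ are balanced, report them. If none is balanced and some are large, treat each large class in the same way as $Y$. If all classes are small, call $Y$ {\em terminal}. Branch over the terminal sets $Y$, and continue with the pair $(W_2,\cU')$, where $\cU'$ consists of the subspaces $W_2+\spn Y'$ for the classes $Y'$ of $Y$.
\end{enumerate}

Let us check that $(W_2,\cU')$ is a state of level $h/2$. The members of $\cU'$ are small and their sum is large, so only their number is in question.

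The set $Z$ of step 3 is the end of a chain $A=Z_0\supset Z_1\supset\dots\supset Z_j=Z$, where $Z_i=S_{Z_{i-1}}(y_i,r_i)$, $y_i\in Z_{i-1}$ and $r_i=r(Z_{i-1})$. A large ball of $Z_i$ is contained in the ball of $Z_{i-1}$ with the same center and radius. Hence
\begin{equation*}
0<r_1\leq r_2\leq\dots\leq r_j\leq r,\mbox{~~where~~}r=r(Z).
\end{equation*}
We have $\Vert y_i-y_l\Vert=r_i$ for $i<l$, and $\Vert x-y_i\Vert=r_i$ for $x\in Z$. Let $o$ be the centroid of $y_1,\dots,y_j$. By (\ref{identity}), every $x\in Z$ satisfies
\begin{equation*}
\Vert x-o\Vert^2=\frac1j\sum_{i=1}^j r_i^2-\frac1{j^2}\sum_{i=1}^j(j-i)r_i^2=\frac1{j^2}\sum_{i=1}^j i\,r_i^2\leq\frac{j+1}{2j}\,r^2 .
\end{equation*}
So $Z$ lies on a sphere with center $o$ and positive radius. Seen from $o$, two points of $Z$ at distance at least $r$ make an angle whose cosine is at most $1-j/(j+1)<1/j$.

Take a maximal subset of $Z$ with pairwise distances at least $r$. By Proposition \ref{packing} it has at most $n2^{h/4}$ points, and by maximality the open balls $C_Z(y)$ around these points cover $Z$. This subset serves only in the proof; the procedure does not choose it. Applying (\ref{saturated}) to step 4, we see that $X$, and hence $Y$, is covered by at most $n2^{h/4}$ subspaces $E$ of dimension less than $h/4$. The differences of points of $Y\cap E$ lie in the lattice $\Lambda(Y)\cap E$, whose rank is less than $h/4$. So $Y\cap E$ meets at most $2^{h/4}$ classes. This gives $|\cU'|\leq n2^{h/2}$, as required.

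Next we count the branches. We give to every alternative a {\em cost} $\kappa\geq0$, so that $\sum2^{-\kappa}\leq1$ at every branching. If the total cost along every branch is at most $\kappa_0$, then the tree has at most $2^{\kappa_0}$ nodes at each depth. When $\cB$ runs through the subsets of a set with at most $n2^{2h}$ elements,
\begin{equation}\label{subsets}
\sum_{\cB}2^{-3h|\cB|}\leq(1+2^{-3h})^{n2^{2h}}\leq e^{n2^{-h}}\leq 2^{n/h}.
\end{equation}
In particular, such a set has at most $2^{3hk+n/h}$ subsets of size at most $k$. The costs are as follows.
\begin{enumerate}
\item[(i)] In an absorption, (\ref{subsets}) allows the cost $3h|\cB|+n/h$. By (\ref{efficient}), this is at most $12(\dim W_\cB-\dim W)+n/h$.
\item[(ii)] In step 3, let $Z_i\in\cA_i$ come from the centers $y_1,\dots,y_i$, and let $x_0\in Z_i$. Then
\begin{equation*}
Z_i=\{x\in A:\Vert x-y\Vert=\Vert x_0-y\Vert\mbox{~for all~}y\in\{y_1,\dots,y_i\}\}.
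\end{equation*}
So $Z_i$ is determined by one point of $A$ and an unordered set of at most $j$ points of $A$. Hence $\log|\cA_i|\leq\log n+2h+3hj+n/h$ for all $i\leq j$. We take this bound as the cost.
\item[(iii)] In step 5, any two of the sets $Y$ which are visited are nested or disjoint. So at most $2|X|$ sets are visited, and at most $|X|$ of them are terminal. The cost is $\log n+2h$.
\end{enumerate}
Along a branch the subspace $W$ only grows, so the differences of dimensions in (i) add up to at most $n$. By Proposition \ref{packing}, the total cost of a branch is at most
\begin{equation*}
12n+\sum_h\Big(\frac{3n}h+2\log n+4h+3hj(h)\Big)\leq 12n+\sum_h\Big(\frac{6n}h+2\log n+7h+192\,n^{2/3}h^{1/3}\Big).
\end{equation*}
Here $h$ runs through the powers of two between $2^{11}$ and $2n$, so the total is $O(n)$. The tree has depth $O(\log n)$, and therefore $2^{O(n)}$ nodes.

At one node we perform $2^{O(n)}$ operations and report $2^{O(n)}$ subspaces. Indeed, an absorption inspects only subsets of size at most $4n/h$, and there are at most $2^{13n}$ of them. Step 2 uses the algorithm of \cite{MV} at most $n2^h$ times. Steps 3 and 5 are covered by (ii) and (iii), since $h$ and $hj$ are $O(n)$. At level $2^{10}$ the set $\cU$ has $O(n)$ members.

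Finally, every rule of the procedure is stated in terms of $L$ and its scalar product, and every alternative is followed. So an isometry carries the tree of one lattice onto the tree of the other. We have proved:
\begin{theorem}\label{halving}
There is an absolute constant $c$ with the following property. To every lattice $L$ of rank $n\geq2$ one can attach, deterministically and in single exponential time, a family $\cF(L)$ of subspaces such that:
\begin{enumerate}
\item[(i)] $1\leq|\cF(L)|\leq c^n$;
\item[(ii)] $n/3\leq\dim U\leq2n/3$ for all $U\in\cF(L)$;
\item[(iii)] every isometry from $L$ onto a lattice $L'$ maps $\cF(L)$ onto $\cF(L')$.
\end{enumerate}
\end{theorem}

\section{The gluing of two lattices}\label{gluing}
\noindent Theorem \ref{halving} alone does not suffice. Applying it again and again, and trying all combinations of choices, we would bound the number of complete flags only by $n^{O(n)}$. The two parts of a lattice have to be treated one after the other, so that their running times are added and not multiplied. This leads to the following problem.

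Let $P$ and $N$ be lattices of positive ranks $a$ and $b$, given as $\Z^a$ and $\Z^b$ with Gram matrices, and put $n=a+b$. Let $G$ be a subgroup of $\Aut(P)\times\Aut(N)\subset GL_n(\Z)$. It acts on $T=P\otimes N$. Let $\beta:T\to\Q/\Z$ be a homomorphism, whose values we write as numbers in $[0,1)$. We want to single out one of the homomorphisms $\beta\circ g$, $g\in G$.

First we build a flag of primitive sublattices $0=P_0\subset P_1\subset\dots\subset P_a=P$, where $P_i$ has rank $i$. Suppose that $P_p\subset P_{p'}$ are consecutive among the members found so far, and that $p'-p\geq2$. Let $P_{p,p'}$ be the projection of $P_{p'}$ orthogonally to $P_p$. Take the first subspace in the computed list $\cF(P_{p,p'})$, and let $P_s$ be its preimage in $P_{p'}$. We say that the integer interval $(p,p']$ {\em splits} into the lower part $(p,s]$ and the upper part $(s,p']$. Both have length at most $\frac23(p'-p)$. When the flag is complete, compute a basis $e_1,\dots,e_a$ of $P$ such that $e_1,\dots,e_i$ generate $P_i$ for all $i$. In the same way we get sublattices $N_k$ and a basis $f_1,\dots,f_b$ of $N$.

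Next we order the basis $e_i\otimes f_k$ of $T$. Start with the {\em rectangle} $(0,a]\times(0,b]$ of all pairs $(i,k)$. A rectangle with more than one pair is cut in two by splitting its longer side (the first side, in case of a tie). All pairs of the lower part precede all pairs of the upper part, and each part is ordered by the same rule. The resulting linear order extends the componentwise order on pairs. The ordered basis depends only on the two Gram matrices.

Let $R=(p,p']\times(q,q']$ be one of the rectangles so obtained. Let $T_{<R}$ be generated by the basis elements which precede $R$, and let $T_{\leq R}$ be generated by these and by the elements of $R$. Since the order extends the componentwise one,
\begin{equation}\label{staircase}
T_{\leq R}=T_{<R}+P_{p'}\otimes N_{q'} .
\end{equation}
Call a subgroup $H\subset G$ {\em adapted} to $R$ if it preserves $P_p$, $P_{p'}$, $N_q$, $N_{q'}$ and $T_{<R}$. By (\ref{staircase}) it then preserves $T_{\leq R}$. The {\em word} of $g\in G$ on $R$ is the sequence of the numbers $\beta(g(e_i\otimes f_k))$, $(i,k)\in R$, in our order.

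We define a procedure $\Min(R,\sigma H)$. It assumes that $H$ is adapted to $R$, and that $\beta\circ g$ has the same restriction to $T_{<R}$ for all $g\in\sigma H$. It returns the set of those $g\in\sigma H$ whose word on $R$ is lexicographically least. If $\sigma'$ is one of them, then this set is the coset $\sigma'H'$, where $H'$ is the stabilizer in $H$ of the restriction of $\beta\circ\sigma'$ to $T_{\leq R}$.

Suppose first that $R$ consists of one pair, with basis element $t$. Let $\beta'$ be the restriction of $\beta\circ\sigma$ to $T_{\leq R}$. The group $H$ acts on $T_{\leq R}/T_{<R}\cong\Z$, and the kernel $H^+$ of this action has index at most $2$. For $g,g'\in H^+$ we have $g't-t\in T_{<R}$, and $\beta'\circ g=\beta'$ on $T_{<R}$. Hence
\begin{equation*}
\beta'(gg't-t)=\beta'(g(g't-t))+\beta'(gt-t)=\beta'(g't-t)+\beta'(gt-t).
\end{equation*}
So $g\mapsto\beta'(gt-t)$ is a homomorphism from $H^+$ to $\Q/\Z$, and its kernel fixes $\beta'$. Its image is finite, hence cyclic, and by (G1) it has at most $3^n$ elements. Thus the $H$-orbit of $\beta'$ has at most $2\cdot3^n$ elements, however large the denominators of $\beta$ are. By (G2) we list the orbit, pick its least element and find the required coset.

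Suppose now that $R$ is cut into a lower part $R_1$ and an upper part $R_2$, say by splitting $(p,p']$ at $s$. The other side is treated in the same way. We do the following:
\begin{enumerate}
\item Compute the stabilizer $K$ of $P_s$ in $H$, and write $\sigma H$ as a union of cosets $\tau K$. The group $H$ acts by isometries on $P_{p,p'}$, and $P_s$ is the preimage of a member of $\cF(P_{p,p'})$. So, by Theorem \ref{halving}, there are at most $c^{p'-p}$ cosets.
\item For each $\tau$, compute $\Min(R_2,\Min(R_1,\tau K))$. Both calls are allowed. The group $K$ is adapted to $R_1$, since $T_{<R_1}=T_{<R}$. So it preserves $T_{\leq R_1}=T_{<R_2}$, and all its subgroups are adapted to $R_2$. The elements returned by the inner call give the same restriction to $T_{<R_2}$. The result is the set of elements of $\tau K$ with least word on $R$.
\item Among these results keep the cosets $\sigma_1H_1,\dots,\sigma_mH_m$ whose word on $R$ is least. Their union is the required set, which we know to be a coset $\sigma_1H'$. So $H'$ is generated by the groups $H_i$ and the elements $\sigma_1^{-1}\sigma_i$. Prune the generators by (G2).
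\end{enumerate}
A call which splits a side of length $\lambda$ makes at most $2c^\lambda\leq(2c)^\lambda$ direct calls. Along a chain of calls the lengths of each side decrease geometrically, with ratio at most $2/3$. So the numbers $\lambda$ add up to at most $3a+3b$. Hence there are at most $(2c)^{3n}$ calls at each of the $O(\log n)$ depths, and the work of each call itself is single exponential. The group $G$ is adapted to the full rectangle, and we conclude:
\begin{proposition}\label{lexmin}
There is an ordered basis $t_1,\dots,t_{ab}$ of $P\otimes N$, depending only on the Gram matrices of $P$ and $N$, with the following property. Given $G\subset\Aut(P)\times\Aut(N)$ and $\beta:P\otimes N\to\Q/\Z$, the set of $g\in G$ for which $(\beta(gt_1),\dots,\beta(gt_{ab}))$ is lexicographically least can be computed deterministically in time $2^{O(a+b)}$ times a polynomial in the size of the input. It is a coset $\sigma H$, where $H$ is the stabilizer of $\beta\circ\sigma$ in $G$.
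\end{proposition}

\section{Computing the canonical form of a lattice}\label{canonical}
\noindent By induction on the rank $n$ of $L$ we define $\Can(L)$, and compute it together with a basis having this Gram matrix and with generators of $\Aut(L)$. For $n=1$ there is only one Gram matrix, and $\Aut(L)=\{\pm1\}$.

Let $n\geq2$ and $U\in\cF(L)$. Let $P\subset U$ be the lattice dual to $L\cap U$, and let $N=\pi_U(L)$. Their ranks $a$ and $b$ satisfy $a+b=n$ and $a,b\leq 2n/3$. The formula
\begin{equation*}
\beta(\xi\otimes\pi_U(x))=\langle\xi,x\rangle\bmod 1,\qquad\xi\in P,\ x\in L,
\end{equation*}
defines a homomorphism $P\otimes N\to\Q/\Z$, because $\pi_U(x)$ determines $x$ up to $L\cap U$.

A {\em frame} at $U$ is a basis $\xi_1,\dots,\xi_a$ of $P$ with Gram matrix $\Can(P)$, together with a basis $\eta_1,\dots,\eta_b$ of $N$ with Gram matrix $\Can(N)$. The group $G=\Aut(P)\times\Aut(N)$ acts on $U\oplus U^\perp$ by orthogonal maps, and it permutes the frames simply transitively.

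The {\em glue matrix} of a frame has the entries $\beta_{ik}=\beta(\xi_i\otimes\eta_k)\in[0,1)$. Let $m_1,\dots,m_a$ be the basis of $L\cap U$ dual to $(\xi_i)$. A vector of $L$ which projects to $\eta_k$ can be changed by any integral combination of the $m_i$. So the vectors
\begin{equation}\label{basis}
m_1,\dots,m_a,\quad \eta_1+\sum_i\beta_{i1}m_i,\ \dots,\ \eta_b+\sum_i\beta_{ib}m_i
\end{equation}
lie in $L$ and form a basis of it. The Gram matrix of (\ref{basis}) depends only on $\Can(P)$, $\Can(N)$ and the glue matrix.

A frame identifies $P$ and $N$ with $\Z^a$ and $\Z^b$, endowed with $\Can(P)$ and $\Can(N)$. The {\em word} of the frame is the sequence of values of $\beta$ on the basis which Proposition \ref{lexmin} attaches to these two matrices. Given the two matrices, the word and the glue matrix determine each other. Call a frame {\em minimal} if its word is least among the frames at $U$. The algorithm is:
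\begin{enumerate}
\item Compute $\cF(L)$ by Theorem \ref{halving}.
\item For each $U\in\cF(L)$, treat $P$ and $N$ recursively. This gives one frame at $U$ and generators of $G$.
\item By Proposition \ref{lexmin}, find a minimal frame at $U$ and generators of the group $K_U\subset G$ whose orbit through this frame is the set of all minimal frames. In the notation of that proposition, $K_U=\sigma H\sigma^{-1}$. Let $B_U$ be the basis (\ref{basis}) of the frame found, and let $Q_U$ be its Gram matrix.
\item Let $\Can(L)$ be the lexicographically least of the matrices $Q_U$. Return it with a basis $B_{U_0}$ such that $Q_{U_0}=\Can(L)$.
\item As generators of $\Aut(L)$ take, for all $U$ with $Q_U=\Can(L)$, the generators of $K_U$ and the linear map which sends $B_{U_0}$ to $B_U$. Prune them by (G2).
\end{enumerate}

All minimal frames at $U$ have the same glue matrix, so $Q_U$ does not depend on the frame found in step 3. Let $\varphi:L\to L'$ be an isometry. It maps $\cF(L)$ onto $\cF(L')$. By induction it maps the frames at $U$ onto the frames at $\varphi(U)$. It preserves their glue matrices and words, and it commutes with the construction (\ref{basis}). Hence $Q_{\varphi(U)}=Q_U$ for all $U$, and $\Can(L')=\Can(L)$.

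Now consider step 5. An element of $K_U$ maps a minimal frame to a frame with the same glue matrix. So it maps one basis (\ref{basis}) to another, and it is an automorphism of $L$. The other maps of step 5 are automorphisms, since they relate bases with equal Gram matrices. Conversely, let $\varphi\in\Aut(L)$ and $U=\varphi(U_0)$. By the preceding paragraph, $Q_U=\Can(L)$ and $\varphi(B_{U_0})$ is the basis of a minimal frame at $U$. So $\varphi(B_{U_0})=g(B_U)$ for some $g\in K_U$, and $\varphi$ lies in the group generated in step 5.

A call in rank $n$ makes at most $2c^n$ direct calls, in ranks at most $2n/3$, and its other work is single exponential. The ranks along a chain of calls add up to at most $3n$. So there are at most $(2c)^{3n}$ calls at each of the $O(\log n)$ depths. Two lattices are isometric if and only if their canonical forms agree, and then the two returned bases give an isometry. This proves:
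\begin{theorem}\label{main}
There is a deterministic algorithm which, given a lattice $L$ of rank $n$ by a rational Gram matrix with entries of bit length at most $\ell$, computes in time $2^{O(n)}\ell^{O(1)}$:
\begin{enumerate}
\item[(i)] a canonical form $\Can(L)$ and a basis of $L$ with this Gram matrix;
\item[(ii)] generators of $\Aut(L)$.
\end{enumerate}
In particular, within the same time one can decide whether two lattices are isometric, and find an isometry if they are.
\end{theorem}

The setting of \cite{PS} also allows additional bilinear forms, which can encode, for example, a module structure on the lattice. Let $(Q,A_1,\dots,A_k)$ and $(Q',A_1',\dots,A_k')$ be tuples of rational $n\times n$ matrices, with $Q$ and $Q'$ positive definite. By Theorem \ref{main} we may suppose that $Q=Q'$ and that the automorphism group $G$ of $Q$ is known. Let it act diagonally on $\Z^n\otimes\Z^n$.

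The entries of the elements of $G$ have polynomial bit length. So we can write down an integer $M$, of polynomial bit length, which exceeds twice the absolute value of every entry of $g^TA_1g$ and $g^TA_1'g$ for all $g\in G$. Two of these matrices are equal as soon as their quotients by $M$ agree modulo $1$. Apply Proposition \ref{lexmin} to $A_1/M$ and to $A_1'/M$. The least words agree if and only if $A_1$ and $A_1'$ lie in one $G$-orbit. In that case transform the two tuples by minimizing elements, replace $G$ by the common stabilizer, and go on to $A_2$ and $A_2'$. We obtain:
\begin{corollary}
One can decide in time $2^{O(n)}$, times a polynomial in the size of the input, whether some $B\in GL_n(\Z)$ satisfies $B^TQB=Q'$ and $B^TA_iB=A_i'$ for all $i$.
\end{corollary}

Many hypermetrics can describe the same Delaunay polytope. In \cite{DD}, for instance, $26$ orbits of extreme rays all give the Schl\"afli polytope. We can now recognize such coincidences. Let $d$ be a non-zero rational hypermetric on the points $0,\dots,m$. By a theorem of Assouad \cite{As} (see also \cite{DL}), $d_{ik}=\Vert v_i-v_k\Vert^2$ for vectors $v_0=0,v_1,\dots,v_m$ which generate a lattice $L$ and are vertices of a full-dimensional Delaunay polytope $D$ of $L$. A Gram matrix of $L$ and the center $o$ of the empty sphere are found from $d$ in polynomial time, the latter from the equations $2\langle o,v_i\rangle=d_{0i}$. Let $d'$ give $v_i'$, $L'$, $D'$ and $o'$ in the same way.

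The vertices of $D$ are the points of $L$ closest to $o$, and they generate $L$ affinely. So $D$ and $D'$ are congruent if and only if some isometry $\varphi:L\to L'$ satisfies $\varphi(o)-o'\in L'$. Take an integer $t$ greater than all $\Vert v_i\Vert$ and $\Vert v_i'\Vert$. Let $L^+$ be generated by $L\times\{0\}$ and $(o,t)$, and define $L'^+$ likewise. The vectors of $L^+$ shorter than $t$ generate exactly $L\times\{0\}$. Hence the isometries $L^+\to L'^+$ are the maps $\pm(\varphi,1)$ with $\varphi$ as above. Theorem \ref{main} gives:
\begin{corollary}
Given two rational hypermetrics whose Delaunay polytopes have dimension $n$, one can decide whether these polytopes are congruent in time $2^{O(n)}$ times a polynomial in the size of the input.
\end{corollary}

\section{Final remarks}
\noindent We made no attempt to optimize the constant $c$, and our proof gives a very large one. Theorem \ref{main} is an asymptotic statement. It does not compete with \cite{PS} in small dimensions, and it does not affect the parameters used in cryptography. It would be interesting to know whether isomorphism can be decided with the same exponent as the shortest vector problem.

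The algorithm of \cite{HR} needs only polynomial space, while ours needs exponential space. We do not know whether single exponential time and polynomial space can be achieved together.

A finite subgroup of $GL_n(\Z)$ preserves a rational positive definite form. So, for $n\geq 2$, Theorem \ref{halving} shows that it has a subgroup of index at most $c^n$ which preserves a rational subspace of dimension between $n/3$ and $2n/3$. Neither this statement nor Theorem \ref{main} uses the classification of finite simple groups or an algorithm for graph isomorphism.

\end{document}
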